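\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\Bor}{\mathsf B}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[Upsilon in positive genus]{An upsilon invariant for homology cylinders of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alishahi constructed upsilon homomorphisms on the smooth homology cobordism group of homology cylinders over a planar surface. We construct upsilon homomorphisms in genus one, for any number of boundary components. They show that the kernel of the map to the topological group has infinite rank in the abelianization. In every higher genus we obtain infinitely many quasimorphisms that are independent on this kernel. The construction uses instanton Floer homology, filtered by the Chern--Simons functional and equivariant for a Klein four-group.
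\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Floer theory is the main source of information about the homology cobordism group $\Theta^3_\Z$ and the smooth knot concordance group. Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} mixed two filtrations of the knot Floer complex by a real parameter and obtained a piecewise linear function $\Upsilon$, whose slope jumps give homomorphisms to $\Z$. In instanton theory, Daemi \cite{Dae} and Nozaki, Sato and Taniguchi \cite{NST} drew homology cobordism invariants from the Chern--Simons filtration. Their work continues Furuta's proof \cite{Fur} that the spheres $\Sigma(2,3,6k-1)$ are independent in $\Theta^3_\Z$.

Let $S_{g,n}$ be the surface of genus $g$ with $n$ boundary components. The smooth homology cobordism classes of homology cylinders over $S_{g,n}$ form a group $\HH_{g,n}$, introduced by Garoufalidis and Levine \cite{GL,Lev}. Let $\KK_{g,n}$ be the kernel of the map from $\HH_{g,n}$ to its topological version. By Freedman's work, $\KK_{g,n}$ contains a copy of $\Theta^3_\Z$. For $g=0$, Cha, Friedl and Kim \cite[Theorem 1.1]{CFK} found a homomorphism from $\HH_{0,n}$ onto an abelian group of infinite rank that is still onto when restricted to $\KK_{0,n}$. Alishahi \cite[Theorem 1.1, Proposition 1.3, Section 5]{Ali} defined an upsilon invariant for graphs, showed that it gives homomorphisms $\HH_{0,n}\to\R$, and used it to take $\Z^\infty$ as the target.

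Both results depend on capping the surface off to a sphere. In positive genus there are abelian quotients coming from torsion \cite{CFK}, which have infinite rank when $n>1$, and there are finitely many homomorphisms to $\Q$ for $n=1$, due to Massuyeau and Sakasai \cite{MS}. All of these are topological invariants and vanish on $\KK_{g,n}$. To our knowledge, no homomorphism $\HH_{g,n}\to\R$ with $g>0$ was known to be nonzero on $\KK_{g,n}$. The aim of this paper is to construct such homomorphisms.

\begin{convention}
Manifolds are smooth and oriented, and $\F=\Z/2$. The groups $\Z^\infty$ and $\Q^\infty$ are direct sums. We identify a homology sphere $Y$ with the central element $Y\#(S_{g,n}\times I)$ of $\HH_{g,n}$. We write $Y_k=\Sigma(2,3,6k-1)$ for $-1/k$ surgery on the left-handed trefoil. A piecewise linear function is continuous and has finitely many pieces on each compact interval.
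\end{convention}

\begin{thm}\label{thm:main}
Let $n\ge0$. Every homology cylinder $X$ over $S_{1,n}$ has an invariant $\Upsilon_X\colon[0,\frac18)\to\R$, which is piecewise linear with integer slopes and vanishes near $0$. It has the following properties.
\begin{enumerate}
\item For each $t$, the map $X\mapsto\Upsilon_X(t)$ induces a homomorphism $\HH_{1,n}\to\R$ that vanishes on the mapping class group.
\item There are numbers $\frac1{120}\ge t_1>t_2>\cdots>0$ such that $\Upsilon_{Y_k}$ vanishes on $[0,t_k]$ and has negative slope immediately to the right of $t_k$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:quot}
For every $n\ge0$ there is an epimorphism $F\colon\HH_{1,n}\to\Z^\infty$ such that the classes $F(Y_k)$ are linearly independent and span a subgroup with torsion quotient. Moreover, there is a homomorphism $\HH_{1,n}\to\Q^\infty$ whose restriction to $\KK_{1,n}$ is surjective.
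\end{thm}

The second sentence extends \cite[Theorem 1.1]{CFK} to genus one. The first shows that the abelianizations of $\HH_{1,0}$ and $\HH_{1,1}$ have infinite rank. On homology spheres, the invariant also constrains indefinite cobordisms.

\begin{prop}\label{prop:ineq}
If $Z$ is a cobordism from a homology sphere $Y$ to a homology sphere $Y'$ and $H_1(Z;\F)=0$, then
\[-3t\,b^-(Z)\le\Upsilon_{Y'}(t)-\Upsilon_Y(t)\le 3t\,b^+(Z).\]
\end{prop}

This has a consequence in every genus.

\begin{thm}\label{thm:qm}
For all $g\ge1$, $n\ge0$ and $t\in[0,\frac18)$, the homomorphism $Y\mapsto\Upsilon_Y(t)$ on $\Theta^3_\Z$ extends to a homogeneous quasimorphism on $\HH_{g,n}$ of defect at most $6gt$. The restrictions of these quasimorphisms to $\KK_{g,n}$ span an infinite-dimensional space.
\end{thm}

These results fall short of the full analogue of Alishahi's theorem in two ways. We do not know whether $\Theta^3_\Z$ survives in the abelianization of $\HH_{g,n}$ when $g\ge2$. In genus one, we prove that $F|_{\KK_{1,n}}$ is onto only up to a torsion cokernel. Our invariant comes from a different Floer theory than hers, and we claim no relation between the two.

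To construct $\Upsilon_X$, we close up $X$ to a homology three-torus. The Klein four-group $H^1(T^2;\F)$ acts on a space of $SO(3)$ connections on this manifold with a single fixed point, a flat connection studied by Ruberman and Saveliev \cite{RS}. This fixed point plays the part that the tower plays in Heegaard Floer homology. It extends over Floer's excision cobordism \cite{BD} without obstruction, because the torus has Euler characteristic zero, and this leads to additivity.

Several ingredients come from earlier work. The Borel construction follows Hutchings \cite{Hut} and Seidel--Smith \cite{SS}. The weight $t$ and the slope jumps follow \cite{OSS}. The use of simply connected cobordisms to separate the $Y_k$ follows \cite{Dae,NST}. Proposition \ref{prop:ineq} is a filtered analogue of the inequality that Daemi, Liu and Miller Eismeier \cite{DLM} proved for Fr{\o}yshov's invariant $q_3$.

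Section \ref{sec:back} reviews the gauge theory. Section \ref{sec:str} builds the equivariant complex and its cobordism maps. Section \ref{sec:ups} defines $\Upsilon$, and Section \ref{sec:app} proves the results above.

\section{Background: Instantons on homology three-tori}\label{sec:back}

A homology cylinder over a surface $S$ is a cobordism from $S$ to itself, a product along $\partial S$, for which both inclusions of $S$ are isomorphisms on homology. The product in $\HH_{g,n}$ is stacking. The inverse of $X$ is $-X$ with its ends exchanged. Capping off the boundary gives a homomorphism $\HH_{g,n}\to\HH_{g,0}$.

Let $T$ be the torus and $G=H^1(T;\F)$. Write $H^*(G)=H^*(G;\F)=\F[x,y]$, and let $\omega=xy(x+y)$. The class $\omega$ restricts to zero on every proper subgroup of $G$.

Let $X$ be a homology cylinder over $T$ that acts trivially on $H_1(T;\Z)$. Its \emph{closure} $M=\widehat X\supset T$ is obtained by identifying the two ends. The restriction $H^1(M;\F)\to G$ is onto, and its kernel is generated by the dual $\beta$ of $T$. Choose a linear section $\kappa$ of the restriction. For $0\ne\xi\in G$, let $L_\xi$ be the flat real line bundle with $w_1=\kappa(\xi)$. The sum $P_\kappa$ of these three lines is a flat $SO(3)$ bundle, and $w_2(P_\kappa)$ is nonzero on $T$.

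\begin{lem}\label{lem:klein}
We have $H^*(M;L_\xi)=0$, and $\kappa$ is determined by $w_2(P_\kappa)$.
\end{lem}

\begin{proof}
Since $H_*(X,T;\F)=0$, the homology of $(X,T)$ with coefficients in $\Z$ twisted by $\kappa(\xi)$ is finite. So $H^*(X;L_\xi)=H^*(T;L_\xi)=0$, and Mayer--Vietoris gives the first claim. For a basis $a,b$ of $G$ we have $w_2(P_\kappa)=\kappa(a)^2+\kappa(a)\kappa(b)+\kappa(b)^2$. Adding $i\beta$ to $\kappa(a)$ and $j\beta$ to $\kappa(b)$ changes this class by $\beta(i\kappa(b)+j\kappa(a))$. The products of this difference with $\kappa(a)$ and $\kappa(b)$ evaluate to $i$ and $j$.
\end{proof}

We use marked connections as in \cite{KM3}; see also \cite[Section 5]{KM2}. A \emph{marked connection} is a connection on an $SO(3)$ bundle with $w_2=w_2(P_\kappa)$, together with an isomorphism of the bundle over $T$ with $P_\kappa|_T$. The isomorphism is taken modulo gauge transformations of determinant one, so the markings form a $G$-torsor. Hence $G$ acts on the space $\BB$ of isomorphism classes of marked connections. The automorphism group of an unmarked connection maps to $G$. The image is the stabilizer of the corresponding point of $\BB$, and the kernel is the automorphism group of the marked connection. We draw two conclusions.

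First, flat marked connections have no automorphisms. Indeed, a flat connection on $T$ with $w_2\neq0$ is isomorphic to $P_\kappa|_T$, whose automorphism group maps isomorphically to $G$. The same then holds for critical points of small perturbations, and for solutions on a four-manifold that are asymptotic to such a point.

Second, $G$ has exactly one fixed point $\theta\in\BB$, given by $P_\kappa$. The only centralizer in $SO(3)$ with four components is the Klein four-group. So a fixed connection has Klein four holonomy, and Lemma \ref{lem:klein} identifies it. By the same lemma, $\theta$ is a nondegenerate critical point of the Chern--Simons functional $\CS$.

Normalize the energy so that the standard instanton has energy one. Consider two connections on a compact four-manifold with the same $w_2$ and isomorphic boundary values, and glue them on the double. The resulting $w_2$ differs from that of a doubled bundle by a class of square zero supported in the collar, so $p_1$ is even. Therefore
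\begin{equation}\label{eq:period}
\text{the energies differ by some $k\in\tfrac12\Z$, and the indices differ by $8k$.}
\end{equation}
In particular $\CS\colon\BB\to\R/\frac12\Z$ is well defined and $G$-invariant, with $\CS(\theta)=0$.

\begin{lem}\label{lem:pert}
There are arbitrarily small $G$-invariant holonomy perturbations $\pi$, vanishing on a fixed neighborhood of $\theta$, such that $\CS_\pi=\CS+\pi$ has nondegenerate critical points.
\end{lem}

\begin{proof}
This is Wasserman's argument \cite{Was}. Holonomy functions separate flat connections, and they separate vectors in the kernels of the Hessians. By compactness, the $G$-translates of finitely many of them give an equivariant map $\Phi$ from $\BB$ to an orthogonal representation $R$ with the following property. For small $h$, the map $\Phi$ is injective on the critical set of $\CS+h\circ\Phi$, and $d\Phi$ is injective on the kernels of the Hessians. We use invariant functions $h$ that vanish near $\Phi(\theta)$.

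If $H\subset G$ has order two, then $G/H$ acts freely on $\BB^H\setminus\{\theta\}$. So for generic $h$ the restriction to $\BB^H$ has finitely many critical points, all nondegenerate in $\BB^H$. At these points the kernel of the full Hessian is anti-invariant under $H$. We remove it by adding to $h$ a small multiple of the squared distance to $R^H$, cut off near their images. The other critical points have trivial stabilizer, and a generic invariant change of $h$ near their images makes them nondegenerate.
\end{proof}

A \emph{lift} $\gamma$ of a critical point is a choice of real value $\ell(\gamma)$ for $\CS_\pi$, called its \emph{level}. Its grading is
\[\gr(\gamma)=8\ell(\gamma)+\delta(\gamma)\in\Z,\]
where $\delta(\gamma)$ is the index of any path from $\gamma$ to $\theta$ minus eight times the drop of $\CS_\pi$ along it. This is well defined by \eqref{eq:period}. The flat connections form a compact set, so $|\delta|\le\Delta$ for a constant $\Delta$ independent of the small perturbation $\pi$. The group $G$ acts on lifts and preserves $\ell$ and $\gr$. Let $q$ be the operator that lowers $\ell$ by $\frac12$ and $\gr$ by $4$. Let $\theta_0$ be the lift of $\theta$ with $\ell=\gr=0$.

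We use the following standard analysis for equations whose solutions have no automorphisms; see \cite{Don}, \cite[Section 3]{KM1} and \cite{KM3}. Generic holonomy perturbations make the moduli spaces regular. Regular moduli spaces of dimension less than eight are compact up to breaking. A one-dimensional moduli space has one end for each once-broken solution. We apply these facts with perturbations that depend on a gradient line in a finite-dimensional manifold, as in \cite{Hut,SS}.

\section{More structure on the instanton complex}\label{sec:str}

\subsection{The equivariant complex}
Let $E$ be the product, over the three nontrivial characters $\chi$ of $G$, of the unit spheres in $\R_\chi^\infty$. It is contractible and $G$ acts freely on it. Put the round metric and the function $\sum_j je_j^2$ on each factor, and let $\phi$ be the sum of these functions. The gradient flow of $\phi$ is invariant and Morse--Smale, and each unstable manifold lies in a finite-dimensional product of spheres. The Morse complex $C_*(E)$, with its augmentation $\aug$, is a free resolution of $\F$ over $\F[G]$.

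Choose small perturbations $\sigma_e$ for $e\in E$, with $\sigma_{\xi e}=\xi\sigma_e$ for $\xi\in G$. We require that they vanish on a common neighborhood of the critical set of $\CS_\pi$, and that
\begin{equation}\label{eq:small}
\|\nabla\sigma_e\|\le\tfrac12\|\nabla\CS_\pi\|.
\end{equation}
The inequality holds once they are small enough, since $\|\nabla\CS_\pi\|$ is bounded below outside that neighborhood. Consider the equations on $E\times\BB$
\begin{equation}\label{eq:flow}
\dot u=-\nabla\phi(u),\qquad \dot{\mathbf a}=-\nabla(\CS_\pi+\sigma_{u})(\mathbf a).
\end{equation}
By \eqref{eq:small}, $\CS_\pi$ strictly decreases unless $\mathbf a$ is constant, and its drop controls the energy. Solutions with constant $\mathbf a$ are regular. Every other solution passes through the region where $\sigma$ may be varied. Since $G$ acts freely on $E\times\BB$, equivariance does not obstruct transversality there. We choose $\sigma$ generic, inductively over the finite-dimensional stages of $E$.

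Let $A_d=A_d(M)$ consist of all formal sums over $\F$ of generators $p\otimes\gamma$. Here $p$ is a critical point of $\phi$, $\gamma$ is a lift, and $|p|+\gr(\gamma)=d$. The level of a sum is the largest $\ell(\gamma)$ occurring in it. Only finitely many generators of degree $d$ lie above any given level. Counting rigid solutions of \eqref{eq:flow} modulo translation defines a differential $\partial$ that commutes with $G$ and $q$. It has two properties.
\begin{enumerate}
\item[(A1)] $\partial=\partial_E\otimes1+\partial'$, where $\partial'$ strictly lowers the level.
\item[(A2)] There is $\eta\in(0,\frac14)$, independent of the small perturbations, such that every entry of $\partial'$ to or from a lift of $\theta$ lowers the level by more than $\eta$.
\end{enumerate}
Property (A2) follows from compactness, because $\theta$ is isolated and nondegenerate. We may always decrease $\eta$.

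Write $A^{\le c}$ for the subcomplex of level at most $c$. Define $\tau\colon A^{\le\eta}\to\F$ by $\tau(p\otimes\theta_0)=\aug(p)$, and by zero on all other generators. By (A2), $\tau$ is a $G$-invariant chain map.

\subsection{Cobordism maps}

\begin{defn}\label{def:adm}
Let $W$ be a connected cobordism from $M_1\sqcup\dots\sqcup M_r$ to $M$, where $r\in\{1,2\}$ and all the boundary components are closures. Suppose that $W$ contains $T\times\Gamma$, where $\Gamma$ is an interval or a tripod, meeting the boundary in the given tori. Suppose also that the sections $\kappa$ extend to a section $G\to H^1(W;\F)$. We call $W$ \emph{admissible of type $\nu$} if
\begin{enumerate}
\item the map $H^1(W;\F)\to H^1(\partial W;\F)$ is injective, and
\item $H^1(W;L_\xi)=0$ and $b^+(W;L_\xi)=\nu$ for each $\xi\ne0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:map}
Let $W$ be admissible of type $\nu$ and let $0<\epsilon<\eta$. For all small enough perturbations there is a $G$-equivariant chain map
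\[f\colon A(M_1)\times\dots\times A(M_r)\to A(M)\]
of degree $-3\nu$, multilinear over $\F[q^{\pm1}]$, with the following properties.
\begin{enumerate}
\item $\ell(f(a_1,\dots,a_r))\le\sum_i\ell(a_i)+\epsilon$.
\item The invariant cocycle $(p_1,\dots,p_r)\mapsto\tau f(p_1\otimes\theta_0,\dots,p_r\otimes\theta_0)$ on the resolution $C_*(E)^{\otimes r}$ represents $\omega^\nu\in H^*(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
Attach cylindrical ends to $W$. We use connections with $w_2=w_2(P_\kappa)$, marked along $T\times\Gamma$. The parameters are gradient half-lines $u_i\colon(-\infty,0]\to E$ and $u\colon[0,\infty)\to E$ with $u(0)=u_1(0)$. Perturb the anti-self-duality equation by \eqref{eq:flow} on each end, using the corresponding half-line, and cut off in the collars. In the collars add a small generic perturbation that depends equivariantly on $(u_1(0),\dots,u_r(0))\in E^r$. Since $G$ acts freely on $E^r$, all moduli spaces can be made regular.

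Let $f$ count the rigid solutions. The level of the outgoing lift is the sum of the incoming levels minus the total drop of the functional, which is an allowed value by \eqref{eq:period}. The ends of the one-dimensional moduli spaces show that $f$ is a chain map. The flat connection $P_\kappa$ on $W$ has index $-3\nu$, so \eqref{eq:period} gives the degree. On the ends $\CS_\pi$ decreases, and on the compact part the perturbation is small. This gives (1).

For (2), let $s$ be the unperturbed equation in energy zero with all limits equal to $\theta$. It is an equivariant Fredholm section, and its zero set $\mathcal Z$ is a compact set of flat connections. The solutions counted in (2) converge to $\mathcal Z$ as the perturbations shrink. In particular, on the ends they stay near $\theta$, where $\pi$ and $\sigma$ vanish. So they are the zeros of a small generic perturbation of the family of sections that $s$ defines over $E^r/G$. The cocycle counts these zeros over each cell. It therefore represents the equivariant Euler class of $s$, pushed forward to $H^*(E^r/G)=H^*(G)$.

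A fixed point of $\mathcal Z$ has Klein four holonomy, so it equals $P_\kappa$ by Definition \ref{def:adm}(1). The linearization at $P_\kappa$ is injective. Its cokernel is $\bigoplus_\xi H^+(W;L_\xi)$, and $G$ acts on the three summands by its three nontrivial characters. Thus $P_\kappa$ is an isolated zero, and it contributes $\omega^\nu$.

Near the rest of $\mathcal Z$, stabilize $s$ by a finite-dimensional representation $R$ that surjects onto the cokernels. This replaces $s$ by an equivariant map $N\to R$, where $N$ is a finite-dimensional $G$-manifold without fixed points. The contribution is the integral over $N$ of the pulled-back Thom class. After shrinking $N$, we can cover it by finitely many invariant open sets, each mapping equivariantly to some $G/H$ with $H\ne G$. Hence a power of $\omega$ vanishes in $H_G^*(N;\F)$. That power annihilates the contribution, which is therefore zero in the domain $H^*(G)$.
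\end{proof}

\subsection{Orientation reversal}
On $-M$ use the perturbation $-\pi$. Each lift $\gamma$ then has a dual lift $\gamma^*$, with opposite level and opposite grading.

\begin{lem}\label{lem:pair}
There is a $G$-invariant, $\F[q^{\pm1}]$-bilinear chain pairing $A(M)\times A(-M)\to\F[q^{\pm1}]$ of degree zero that does not raise the total level. Its level-preserving part is $\aug\otimes\aug$ times the pairing for which the lifts $\gamma$ and $\gamma^*$ give dual bases.
\end{lem}

\begin{proof}
Regard $\R\times M$ as a cobordism with two incoming ends, and count solutions as above. Keep $\pi$ along the whole cylinder. Require all other perturbations to vanish near the critical set and to satisfy \eqref{eq:small}. Nonconstant connections then strictly lower $\CS_\pi$. Constant connections are regular, and they are rigid exactly when both critical points in $E$ have index zero.
\end{proof}

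\section{The Borel complex and Upsilon}\label{sec:ups}

Let $Q_*$ be a resolution of $\F$ by finitely generated free $\F[G]$-modules. An element of degree $d$ of the \emph{Borel complex} $\Bor(A)$ is a sequence $z=(z_k)$ with $z_k\in\Hom_G(Q_k,A_{d+k})$ whose level $\ell(z)=\sup_k\ell(z_k)$ is bounded above. The differential is the usual one. For $0\le t<\frac18$, put
\[\|z\|_t=\sup_k\big(\ell(z_k)-t(d+k)\big).\]
A cycle $z$ of level at most $\eta$ has a class $\tau(z)\in H^*(G)$.

\begin{defn}
A homogeneous cycle of $\Bor(A)$ is \emph{generating} if it is homologous to a cycle $z'$ with $\ell(z')\le\eta$ and $\tau(z')\ne0$. Let $\Upsilon_A(t)$ be the infimum of $\|z\|_t$ over generating cycles $z$.
\end{defn}

Comparison maps between resolutions preserve $k$. So $\Upsilon_A$ does not depend on $Q_*$, nor on a basis of $G$.

\subsection{A finite model}
Choose a basis $a,b$ of $G$ and use the minimal resolution. Then $\Bor(A)$ consists of power series of bounded level in variables $x,y$ of degree $-1$, with coefficients in $A$. The differential is
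\[\partial_E\otimes1+\partial'+x(1+a)+y(1+b).\]
Fix a contraction of $C_*(E)$ onto a minimum $p_0$, with projection $\aug$. Apply the homological perturbation lemma, with the last three terms as the perturbation. The series converge, because each of these terms lowers the level by a definite amount or raises the degree in $x,y$.

We obtain a complex $(C,D)$ and inverse homotopy equivalences $\iota\colon C\to\Bor(A)$ and $\rho\colon\Bor(A)\to C$. The module $C$ is free over $\F[x,y,q^{\pm1}]$, with one generator for each critical point. Polynomials suffice here, because a coefficient of large degree in $x,y$ has large grading and hence large level. The formulas of the perturbation lemma give the following.
\begin{itemize}
\item All maps and homotopies are $\F[x,y,q^{\pm1}]$-linear and do not raise the level. Hence $\iota$ and $\rho$ do not raise $\|\cdot\|_t$.
\item The level-preserving part of $D$ is $x(1+a)+y(1+b)$, acting on the permutation module spanned by the lifts. The level-preserving part of $\iota$ is a right inverse of $\aug\otimes1$.
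\item Modulo $(x,y)$, the map $D$ is the Floer differential for $\pi+\sigma_{p_0}$.
\item Entries of $D$ or $\iota$ between a lift of $\theta$ and a lift of another critical point lower the level by more than $\eta$.
\end{itemize}

Now set $x=1$ and extend scalars to $K=\F(y)(q)$. This gives a finite-dimensional $K$-vector space $V$ with a differential $D$. For $c\in K$, put $\|c\|_t=-\frac12(1-8t)\,\mathrm{ord}_q(c)$. Choose a lift $\gamma_i$ of each critical point, and put
\[\Big\|\sum c_i\gamma_i\Big\|_t=\max_i\big(\|c_i\|_t+\ell(\gamma_i)-t\,\gr(\gamma_i)\big).\]
This agrees with the earlier definition on homogeneous elements of $C$, and $\|\cdot\|_0$ is the level. Let $\mathcal O\subset K$ be the valuation ring of $\mathrm{ord}_q$. Its units have $\|\cdot\|_t=0$ for all $t$.

\begin{lem}\label{lem:rank}
The module $H(V^{\le0})=H(V^{\le\eta})$ is free of rank one over $\mathcal O$. A cycle $v\in V^{\le\eta}$ generates it if and only if $\tau\iota(v)\neq0$. Call a cycle of $V$ generating if it is homologous to such a $v$. Then
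\[\Upsilon_A(t)=\min\{\|v\|_t: v\in V\text{ is generating}\}.\]
Moreover, the infimum defining $\Upsilon_A(t)$ is attained at a cycle homologous to some $z'$ with $\ell(z')\le0$ and $\tau(z')\ne0$.
\end{lem}

\begin{proof}
Over $\F(y)$, the operator $(1+a)+y(1+b)$ is acyclic on $\F(y)[G/H]$ for every $H\ne G$. So the part of $V$ at a single level $c$ is acyclic unless $c\in\frac12\Z$. In that case its homology is spanned by a lift of $\theta$. It follows that $H(V^{\le0})=H(V^{\le\eta})$. It also follows that $V^{\le0}/qV^{\le0}$ has one-dimensional homology, detected by $\tau\iota$. Each torsion summand of $H(V^{\le0})$ would contribute two dimensions to this homology. So there is no torsion and the rank is one, which proves the first two claims.

The map $\rho$ takes generating cycles of $\Bor(A)$ to generating cycles of $V$, and it does not raise $\|\cdot\|_t$. Conversely, Gaussian elimination shows that the minimum in $V$ is attained at some $v=v'+Dv''$, where $v'\in V^{\le0}$ and $\tau\iota(v')\ne0$. Multiply by a unit of $\mathcal O$ to clear the denominators of $v'$ and $v''$. Then homogenize with powers of $x$ and apply $\iota$. This gives the required cycles in $\Bor(A)$.
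\end{proof}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $\Upsilon_A(0)=0$, and $\Upsilon_A(t)/(1-8t)$ is a $\Delta$-Lipschitz function of $t/(1-8t)$.
\item For each $t$ there is a lift $\gamma$ with $\Upsilon_A(t)=\ell(\gamma)-t\,\gr(\gamma)$.
\item There is a generating cycle $\theta_0+v'$ in $V$ with $\ell(v')\le-\eta$. Consequently $\Upsilon_A(t)\le0$ for $t\le\eta/(8\eta+\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $H(V^{\le0})\to H(V)$ is injective, so no generating cycle has negative level. Thus $\Upsilon_A(0)=0$. The rest of (1) follows from the identity
\begin{equation}\label{eq:wt}
\ell(\gamma)-t\,\gr(\gamma)=(1-8t)\ell(\gamma)-t\,\delta(\gamma).
\end{equation}
Part (2) holds because the minimum is attained. For (3), the cycle $D\theta_0$ lies in $V^{\le-\eta}$. The group $H(V^{\le-\eta})=H(qV^{\le0})$ injects into $H(V)$, so $D\theta_0=Dv'$ for some $v'\in V^{\le-\eta}$. The bound on $\Upsilon_A$ now follows from \eqref{eq:wt}.
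\end{proof}

\subsection{Cobordisms and duality}

\begin{prop}\label{prop:sub}
The map $f$ of Proposition \ref{prop:map} takes generating cycles to generating cycles, and
\[\Upsilon_{A(M)}(t)\le\sum_{i=1}^r\Upsilon_{A(M_i)}(t)+3\nu t+\epsilon.\]
\end{prop}

\begin{proof}
The map $f$ induces a multilinear chain map of Borel complexes. For $r=2$ it is the cup product, defined by a diagonal $Q_*\to Q_*\otimes Q_*$. The diagonal preserves the total degree, so
\[\|f(z_1,\dots,z_r)\|_t\le\sum_i\|z_i\|_t+3\nu t+\epsilon.\]
By Lemma \ref{lem:rank}, it suffices to show that $\tau f(z_1',\dots,z_r')\neq0$ for cycles $z_i'$ with $\ell(z_i')\le0$ and $\tau(z_i')\ne0$.

Since $\epsilon<\eta$, the map $\tau f$ factors through the quotients $A(M_i)^{\le0}/A(M_i)^{\le-\eta}$. By (A2), each quotient splits as a $G$-complex into $(C_*(E)\otimes\theta_0)\oplus A_i'$. The summand $A_i'$ has a finite filtration with pieces $C_*(E)\otimes\F[G/H]$, where $H\ne G$. So its Borel homology is annihilated by a power of $\omega$. On homology, $\tau f$ is $H^*(G)$-multilinear and takes values in the domain $H^*(G)$. Hence the summands $A_i'$ contribute nothing. Proposition \ref{prop:map}(2) now gives
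\[\tau f(z_1',\dots,z_r')=\omega^\nu\,\tau(z_1')\cdots\tau(z_r')\ne0.\qedhere\]
\end{proof}

\begin{prop}\label{prop:dual}
$\Upsilon_{A(-M)}=-\Upsilon_{A(M)}$.
\end{prop}

\begin{proof}
Extend the pairing of Lemma \ref{lem:pair} bilinearly in $x$ and $y$. It is $G$-invariant and $a^2=b^2=1$, so the operators $1+a$ and $1+b$ are self-adjoint. The extension is therefore a chain pairing of Borel complexes. Through $\iota$ it gives a chain pairing $V\times V^*\to K$, where $V^*$ is the finite model for $-M$.

In the bases $\gamma_i$ and $\gamma_i^*$, the matrix of this pairing is the identity plus entries that strictly lower the level. These entries strictly lower $\|\cdot\|_t$ as well. So the pairing identifies $V^*$ isometrically with the dual of $V$.

The annihilator of the boundaries in $V$ is the space of cycles in $V^*$. Hence, for a generating cycle $v$, Gaussian elimination gives
\[\min_{v''}\|v+Dv''\|_t=\max_{v^*}\big(\|\langle v,v^*\rangle\|_t-\|v^*\|_t\big),\]
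where $v^*$ ranges over the nonzero cycles of $V^*$. Both homologies are one-dimensional. Thus
\[\Upsilon_{A(M)}(t)+\Upsilon_{A(-M)}(t)=\|\langle v,v^*\rangle\|_t\]
for generating cycles $v$ and $v^*$. The right side is a constant multiple of $1-8t$, and the left side vanishes at $t=0$.
\end{proof}

Apply Proposition \ref{prop:sub} to product cobordisms in both directions. It shows that $\Upsilon_{A(M)}$ converges uniformly as the perturbations tend to zero, and that the limit is independent of the metric. We call the limit $\Upsilon_{M,\kappa}$. Propositions \ref{prop:sub} and \ref{prop:dual} hold for it, with $\epsilon=0$.

\begin{lem}\label{lem:PL}
The function $\Upsilon_{M,\kappa}$ is piecewise linear with integer slopes, and it vanishes near $0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}, the function is continuous and $|\Upsilon_{M,\kappa}(t)|\le\Delta t$. Each of its values has the form $c-mt$, where $c$ is a lifted critical value of $\CS$, $m\in\Z$, and $|m-8c|\le\Delta$. These bounds give $(1-8t)|c|\le2\Delta t$. The critical values are finite modulo $\frac12\Z$. So over a compact interval the graph lies in finitely many of these lines. Vanishing near $0$ follows from Lemma \ref{lem:basic}(3), applied to $M$ and $-M$, together with Proposition \ref{prop:dual}.
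\end{proof}

\section{Application: Cobordism groups of homology cylinders}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
First let $X$ and $X'$ be cylinders over $T$ that act trivially on $H_1(T;\Z)$. Attach $T\times I\times I$ to $I\times(\widehat X\sqcup\widehat{X'})$ along collars of the two tori. This gives the excision cobordism $W$ from $\widehat X\sqcup\widehat{X'}$ to $\widehat{XX'}$. It is homotopy equivalent to $\widehat X\cup_T\widehat{X'}$. So any two sections $\kappa$ and $\kappa'$ extend over $W$, and they induce a section $\kappa''$ on $\widehat{XX'}$. By Mayer--Vietoris and Lemma \ref{lem:klein}, $W$ is admissible of type $0$. Therefore
\begin{equation}\label{eq:sub}
\Upsilon_{\widehat{XX'},\kappa''}\le\Upsilon_{\widehat X,\kappa}+\Upsilon_{\widehat{X'},\kappa'}.
\end{equation}

On $T^3$ the only flat marked connection is $\theta$, so $\Upsilon_{T^3,\kappa'}=0$. Take $X'=T\times I$ in \eqref{eq:sub}. As $\kappa'$ varies, $\kappa''$ runs over all sections. Hence $\Upsilon_{\widehat X,\kappa}$ is independent of $\kappa$, and we denote it by $\Upsilon_X$. It depends only on the pair $(\widehat X,T)$. In particular, it is unchanged when $X$ is conjugated by a mapping class.

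A homology cobordism from $X$ to $X'$ closes up to a homology cobordism from $\widehat X$ to $\widehat{X'}$ containing $T\times I$. As in Lemma \ref{lem:klein}, its cohomology with coefficients in $L_\xi$ vanishes. So it is admissible of type $0$ in both directions, and $\Upsilon_X=\Upsilon_{X'}$. The closure of $X^{-1}$ is $-\widehat X$, so $\Upsilon_{X^{-1}}=-\Upsilon_X$. Applying \eqref{eq:sub} to $X'^{-1}X^{-1}$ gives the reverse of \eqref{eq:sub}. Thus $\Upsilon$ is additive.

For a general cylinder $X$ over $S_{1,n}$, cap off the boundary. The result is uniquely a product $X_0\varphi$, where $\varphi$ lies in the mapping class group $SL_2(\Z)$ of $T$ and $X_0$ acts trivially on $H_1(T;\Z)$. Put $\Upsilon_X=\Upsilon_{X_0}$. Since
\[X_0\varphi\cdot X_0'\varphi'=X_0(\varphi X_0'\varphi^{-1})\cdot\varphi\varphi',\]
conjugation invariance shows that this is a homomorphism. It vanishes on mapping classes. The stated regularity is Lemma \ref{lem:PL}.
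\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ineq}]
Sum $Z$ with $I\times T^3$ along arcs joining the boundary components. This gives a cobordism $W_Z$ from $T^3\#Y$ to $T^3\#Y'$. By Mayer--Vietoris, $H^1(W_Z;\F)=H^1(T^3;\F)$ and $H^1(W_Z;L_\xi)=0$. Also $H^2(W_Z;L_\xi)=H^2(Z;\R)$, with the same intersection form. So $W_Z$ is admissible of type $b^+(Z)$, which gives the upper bound. The lower bound follows by viewing $-Z$ as a cobordism from $Y'$ to $Y$.
\end{proof}

\subsection{Brieskorn spheres and upsilon}
We use the following facts from \cite{FS,Aus}. Let $P$ be the round Poincar\'e sphere, suitably oriented. It has two irreducible flat $SU(2)$ connections $\alpha$ and $\alpha'$, both nondegenerate. Relative to the trivial connection, they have lifts with $(\gr,\ell)=(1,\frac1{120})$ and $(5,\frac{49}{120})$. There is exactly one trajectory of energy $\frac1{120}$ from $\alpha$ to the trivial connection. It is the quotient of the standard instanton on $S^4$, and it is regular.

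\begin{lem}\label{lem:P}
$\Upsilon_P(t)<0$ for $\frac1{120}<t<\frac18$.
\end{lem}

\begin{proof}
The flat marked connections on $M=T^3\#P$ are $\theta$ and two Morse--Bott copies of $SO(3)$, formed by the gluing parameters for $\alpha$ and $\alpha'$. Let $Z$ be the three-handle cobordism from $M$ to $T^3\sqcup P$. Restriction identifies the flat connections on $Z$ with those on $M$. They are regular, by Mayer--Vietoris.

Take $\pi$ to be a small multiple of an invariant function that is Morse on both copies of $SO(3)$. Below we suppress errors in $\ell$ that tend to zero with $\pi$. By additivity of the index on $Z$, a critical point of Morse index $j$ has a lift with $(\gr,\ell)$ equal to $(1+j,\frac1{120})$ or $(5+j,\frac{49}{120})$. In particular $\delta\ge0$ for every critical point. A lift of level at most $\frac1{120}$ is therefore of one of three kinds:
\begin{itemize}
\item it has level $\frac1{120}$ and grading at least $1$;
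\item it is $\theta_0$;
\item it has level at most $-\frac{11}{120}$.
\end{itemize}

Let $\gamma$ be a lift with $(\gr,\ell)=(1,\frac1{120})$, so that it comes from a local minimum. Consider the one-dimensional moduli space on $Z$ from $\gamma$ to $\theta$ on $T^3$ and the trivial connection on $P$. Its energy is $\frac1{120}$, so there is no bubbling and no breaking on the $T^3$ end. Two kinds of ends remain.

An end of the first kind is a trajectory from $\gamma$ to a lift of grading $0$ and nonnegative level, followed by a solution on $Z$. That lift must be $\theta_0$, and the solution on $Z$ is the unique flat one. An end of the second kind is a nearly flat solution on $Z$ from $\gamma$ to $(\theta,\alpha)$, followed by the trajectory on $P$. By the Morse--Bott description \cite{AB}, these nearly flat solutions correspond to flat connections on $Z$ that restrict to the unstable manifold of $\gamma$ in $SO(3)$. That manifold is a point, so there is exactly one end of the second kind.

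The total number of ends is even, so $\theta_0$ has coefficient $1$ in the Floer differential of $\gamma$. For reasons of degree, this is also its coefficient in $D\gamma$. Add $D\gamma$ to the cycle of Lemma \ref{lem:basic}(3). The result is a generating cycle of level at most $\frac1{120}$ in which the lift $\theta_0$ does not occur. By \eqref{eq:wt},
\[\Upsilon_P(t)\le\max\big\{\tfrac1{120}-t,\ -\tfrac{11}{120}(1-8t)\big\}.\qedhere\]
\end{proof}

\begin{lem}\label{lem:strict}
Let $Z$ be a simply connected, negative definite cobordism between homology spheres $Y$ and $Y'$. There is $\eta'>0$ such that, whenever $\Upsilon_Y(t)<0$,
\[\Upsilon_{Y'}(t)\le\max\{\Upsilon_Y(t)-\eta',\ -\tfrac12(1-8t)\}.\]
\end{lem}

\begin{proof}
The only flat marked connection on $W_Z$ is $P_\kappa$. By compactness there is $\eta'\in(0,\eta/2)$ such that, for small perturbations, every solution that lowers the level by at most $\eta'$ has both limits equal to $\theta$. Take $\epsilon<\eta/2$, and let $\tilde f=\rho f\iota$ be the induced map of finite models. It takes generating cycles to generating cycles, by Proposition \ref{prop:sub}. It has degree zero and raises $\|\cdot\|_t$ by at most $\epsilon$.

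Suppose $\gamma$ is not a lift of $\theta$. Then the terms of $\iota\gamma$ that involve $\theta$ have level below $\ell(\gamma)-\eta$. So $\tilde f$ lowers the level of $\gamma$ by at least $\eta'$, and hence lowers $\|\gamma\|_t$ by at least $\eta'$.

Write a minimizing generating cycle for $Y$ as $c\theta_0+v'$, where $v'$ involves only the other critical points. For small perturbations we have $\|c\|_t<0$, which forces $\|c\|_t\le-\frac12(1-8t)$. Apply $\tilde f$ and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $Y_0=S^3$. Attaching a $(-1)$-framed two-handle along a Seifert longitude of the trefoil gives a negative definite cobordism from $Y_k$ to $Y_{k+1}$. The longitude and the surgery slope together kill the meridian, so this cobordism is simply connected. By Proposition \ref{prop:ineq},
\[0\ge\Upsilon_{Y_1}\ge\Upsilon_{Y_2}\ge\cdots.\]
Since $Y_1=\pm P$, Lemma \ref{lem:P} shows that all these functions are negative on $(\frac1{120},\frac18)$. Let $t_k=\inf\{t:\Upsilon_{Y_k}(t)<0\}$. Then $0<t_k\le\frac1{120}$, and the slope immediately to the right of $t_k$ is negative. Letting $t$ decrease to $t_k$ in Lemma \ref{lem:strict} gives $\Upsilon_{Y_{k+1}}(t_k)<0$. Hence $t_{k+1}<t_k$.
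\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
Let $F_k(X)\in\Z$ be the jump in the slope of $\Upsilon_X$ at $t_k$. Each $F_k$ is a homomorphism. For a given $X$, only finitely many $F_k(X)$ are nonzero. So $F=(F_k)$ maps $\HH_{1,n}$ to $\Z^\infty$.

We have $F_k(Y_j)=0$ for $k>j$, and $F_j(Y_j)\neq0$. Thus $F(Y_1),\dots,F(Y_j)$ span a subgroup of finite index in $\Z^j$. Now replace the target by the image of $F$, which is again free abelian of countably infinite rank. This proves the first statement.

The $F(Y_k)$ span a free abelian group of infinite rank. Choose a surjection from it onto $\Q^\infty$. Since $\Q^\infty$ is divisible, the surjection extends over $\Z^\infty$. The $Y_k$ lie in $\KK_{1,n}$, which proves the second statement.
\end{proof}

\subsection{Higher genus and upsilon}

\begin{lem}\label{lem:cl}
If a homology sphere $Y$ is a product of $h\ge1$ commutators in $\HH_{g,0}$, then $|\Upsilon_Y(t)|\le3t(4gh+2)$.
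\end{lem}

\begin{proof}
Write $S=S_{g,0}$, and use coefficients in $\F$. Suppose $Y=\prod_{i=1}^h[X_i,X_i']$, and let $M$ be the closure of this product of $4h$ cylinders. The given relation closes up to a homology cobordism from $Y\#(S\times S^1)$ to $M$. Glue it to $(I\times Y)\natural(S\times D^2)$. This gives a cobordism $N$ from $Y$ to $M$ with $H_2(N,M)\cong H^2(N,Y)\cong\F$.

Identify the $4h$ blocks of $M$ in pairs, $X_i$ with $X_i^{-1}$ and $X_i'$ with $X_i'^{-1}$, as for the sides of a $4h$-gon. All the corners meet along one copy of $S$, which has a neighborhood $S\times D^2$. So the quotient is a smooth four-manifold $W$ with boundary $Y$, up to orientation. Let $L\subset W$ be the image of $M$. The groups $H_2(S)$, $H_2(L,S)$ and $H_2(W,L)=H_2(N,M)$ have dimensions $1$, $4gh$ and $1$. Hence $\dim H_2(W)\le4gh+2$.

Surgery on loops representing a basis of $H_1(W)$ kills that group. By an Euler characteristic count, it leaves $\dim H_2$ unchanged. Remove a ball and apply Proposition \ref{prop:ineq}.
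\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
By capping, we may work in $\HH=\HH_{g,0}$. Let $\Lambda\subset\Theta^3_\Z$ be the subgroup of classes lying in $[\HH,\HH]$. Applying Lemma \ref{lem:cl} to multiples of $Y\in\Lambda$ gives
\[|\Upsilon_Y(t)|\le12gt\,\scl(Y),\]
where $\scl$ is the stable commutator length in $\HH$.

Choose elements of $\HH$ that lift a basis of $H_1(\HH;\Q)$. Let $\mathcal Q$ be the set of homogeneous quasimorphisms of defect at most $6gt$ that vanish on these elements. It is convex, closed and pointwise bounded, and hence compact for pointwise convergence. Bavard's duality theorem \cite{Bav} says that, on the commutator subgroup, $\scl$ is the supremum of $\psi/(2\,\mathrm{defect}(\psi))$ over homogeneous quasimorphisms $\psi$ of nonzero defect. Therefore
\[\sup_{\psi\in\mathcal Q}\psi(Y)=12gt\,\scl(Y)\qquad(Y\in\Lambda).\]

Homogeneous quasimorphisms are additive on commuting elements. So $\mathcal Q$ restricts to a compact convex subset of $\Hom(\Lambda,\R)$. If $\Upsilon(t)|_\Lambda$ lay outside this subset, a finite linear combination of evaluations would strictly separate them. By compactness we could take its coefficients to be rational, and then integral. This would give $Y\in\Lambda$ with $\Upsilon_Y(t)>12gt\,\scl(Y)$, a contradiction.

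So some $\psi\in\mathcal Q$ agrees with $\Upsilon(t)$ on $\Lambda$. On $\Theta^3_\Z$, the difference $\Upsilon(t)-\psi$ factors through a subgroup of $H_1(\HH;\Z)$. It therefore extends to a homomorphism $\HH\to\R$. Adding this homomorphism to $\psi$ gives the required quasimorphism.

Finally, the functions $\Upsilon_{Y_k}$ are linearly independent by Theorem \ref{thm:main}(2). So the restrictions of these quasimorphisms to the subgroup of $\KK_{g,n}$ generated by the $Y_k$ span an infinite-dimensional space.
\end{proof}

\begin{thebibliography}{KM3}

\bibitem[Ali]{Ali} A. Alishahi, \emph{Upsilon invariant for graphs and the homology cobordism group of homology cylinders}, arXiv:2202.10614.

\bibitem[Aus]{Aus} D. Austin, \emph{Equivariant Floer groups for binary polyhedral spaces}, Math. Ann. \textbf{302} (1995).

\bibitem[AB]{AB} D. Austin and P. Braam, \emph{Morse--Bott theory and equivariant cohomology}, The Floer Memorial Volume, Birkh\"auser, 1995.

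\bibitem[Bav]{Bav} C. Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. \textbf{37} (1991).

\bibitem[BD]{BD} P. Braam and S. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer Memorial Volume, Birkh\"auser, 1995.

\bibitem[CFK]{CFK} J. C. Cha, S. Friedl and T. Kim, \emph{The cobordism group of homology cylinders}, Compos. Math. \textbf{147} (2011).

\bibitem[Dae]{Dae} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. \textbf{169} (2020).

\bibitem[DLM]{DLM} A. Daemi, X. Liu and M. Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[Don]{Don} S. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. \textbf{61} (1990).

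\bibitem[Fur]{Fur} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. \textbf{100} (1990).

\bibitem[GL]{GL} S. Garoufalidis and J. Levine, \emph{Tree-level invariants of three-manifolds, Massey products and the Johnson homomorphism}, Proc. Sympos. Pure Math. \textbf{73} (2005).

\bibitem[Hut]{Hut} M. Hutchings, \emph{Floer homology of families I}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[KM1]{KM1} P. Kronheimer and T. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. \textbf{4} (2011).

\bibitem[KM2]{KM2} P. Kronheimer and T. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES \textbf{113} (2011).

\bibitem[KM3]{KM3} P. Kronheimer and T. Mrowka, \emph{Tait colorings, and an instanton homology for webs and foams}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Lev]{Lev} J. Levine, \emph{Homology cylinders: an enlargement of the mapping class group}, Algebr. Geom. Topol. \textbf{1} (2001).

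\bibitem[MS]{MS} G. Massuyeau and T. Sakasai, \emph{Morita's trace maps on the group of homology cobordisms}, arXiv:1606.08244.

\bibitem[NST]{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[OSS]{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017).

\bibitem[RS]{RS} D. Ruberman and N. Saveliev, \emph{Rohlin's invariant and gauge theory, I. Homology 3-tori}, Comment. Math. Helv. \textbf{79} (2004).

\bibitem[SS]{SS} P. Seidel and I. Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[Was]{Was} A. Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969).

\end{thebibliography}

\end{document}
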